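\documentclass[12pt,a4paper,leqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\TT}{\mathfrak{T}}
\newcommand{\NN}{\mathfrak{N}}
\newcommand{\tK}{\tilde K}

\numberwithin{equation}{section}
\makeatletter
\let\c@subsection\c@equation
\makeatother

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title[$Tb$ theorems under H\"ormander's condition]{Global and local $Tb$ theorems under H\"ormander's condition on metric measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
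We prove global and local $Tb$ theorems for kernels whose only smoothness is H\"ormander's integral condition. The measure is upper doubling, and the space is any separable regular quasimetric space. Geometric doubling is needed only to control a multiplication operator. Examples show that the global theorem fails under the mean version of H\"ormander's condition, and also for irregular quasimetrics. The latter answers a question of Hyt\"onen and Martikainen.
\end{abstract}

\maketitle

\section{Introduction}

H\"ormander's integral condition \cite{Ho} is the natural smoothness hypothesis for the half of Calder\'on--Zygmund theory which starts from an $L^2$ bound. The other half, which produces that bound, has needed more. The $T1$ and $Tb$ theorems of David, Journ\'e and Semmes \cite{DJ,DJS} concern H\"older continuous kernels, and Tolsa \cite{To1} recorded that the case of H\"ormander kernels was unsettled even for doubling measures. For the $T1$ theorem, Figiel \cite{Fi} and Deng, Yan and Yang \cite{DYY} reached a Dini condition with an extra half power of the logarithm. Grau de la Herr\'an and Hyt\"onen \cite{GH} carried this over to non-doubling measures on $\R^n$, and Li \cite{Li} recently obtained the plain Dini condition for Lebesgue measure. There is a similar discrepancy concerning the space. The weak type estimates of Nazarov, Treil and Volberg \cite{NTV1} hold on separable metric spaces, whereas the metric version of their $Tb$ theorem \cite{NTV3}, due to Hyt\"onen and Martikainen \cite{HM}, requires geometric doubling. Here we remove both restrictions at once.

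As in \cite{HM}, we work with an upper doubling measure on a regular quasimetric space. The kernel satisfies H\"ormander's condition and an integrated size estimate, the functions $b_1$ and $b_2$ need only have large averages over balls, and the space is merely separable. We bound the operator modulo a multiplication operator, which is all that can be true in this generality. On geometrically doubling spaces we bound the multiplier too, so the main theorem of \cite{HM} is a special case.

The same proof gives a local $Tb$ theorem, in which every ball has its own pair of bounded test functions. For H\"older kernels such results go back to Christ \cite{Ch}, and for non-doubling measures to \cite{NTV2,HM2}. Hyt\"onen and Nazarov \cite{HN} and Merlo, Mourgoglou and Puliatti \cite{MMP} allow much rougher test functions, again for H\"older kernels on geometrically doubling spaces. We do not treat unbounded test functions.

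The proof has three main ingredients. The first is a martingale inequality, Proposition \ref{key}. H\"ormander's condition bounds the sum, over all scales above a given one, of the oscillations of the kernel, but it gives no rate of decay. We therefore measure the distance between two scales by how far the martingales of the functions in question move between them. The inequality says that, measured in this way, the oscillations decay at exactly the rate that we need.

The second is a Markov chain, built from the kernel itself, which takes the place of random dyadic cubes and requires no covering property of the space. The passage from products of Markov operators to martingales is Rota's \cite{Ro}. We then split each scale of the kernel into high and low frequency interactions, as is also done in \cite{Li}.

The third is a selection procedure. Outside a small set, it replaces the whole system of test functions by boundedly many functions, which we treat as a single vector. On the small set we suppress the kernel in the manner of \cite{NTV4}, and the error is absorbed.

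The results are stated in the next section and proved in Sections \ref{sec:red}--\ref{sec:syn}. The last section contains the counterexamples.

\section{Preliminaries and the main results}

\subsection{The space and the measure}
Let $(X,\rho)$ be a separable quasimetric space which is regular in the sense of \cite{HM}: for each $\epsilon>0$ there is $A(\epsilon)<\infty$ with
\[
\rho(x,y)\le(1+\epsilon)\rho(x,z)+A(\epsilon)\rho(z,y).
\]
Metrics and their positive powers are examples. Let $\mu\neq0$ be an upper doubling Borel measure \cite{Hy}. Thus $\mu(B_\rho(x,r))\le\lambda(x,r)$, where $B_\rho(x,r)=\{y:\rho(x,y)<r\}$, and the positive finite function $\lambda$ is non-decreasing in $r$ and satisfies $\lambda(x,2r)\le C_\lambda\lambda(x,r)$. The space is called geometrically doubling if each ball is covered by a bounded number of balls of half the radius. We assume this only where we say so.

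\subsection{H\"ormander kernels}
Let $K$ be a Borel function off the diagonal of $X^2$, and let $K^*(x,y)=K(y,x)$. We call $K$ a H\"ormander kernel if, for some $C_K\ge2$, both $K$ and $K^*$ satisfy
\begin{gather}
\int_{r\le\rho(x,y)<2r}|K(x,y)|\,d\mu(y)\le C_K\frac{\mu(B_\rho(x,2r))}{\lambda(x,r)},\label{size}\\
\int_{\rho(x,y)\ge C_K\rho(x,x')}|K(x,y)-K(x',y)|\,d\mu(y)\le C_K\label{horm}
\end{gather}
for all $x\ne x'$ and $r>0$. If $\mu$ is doubling and $\lambda(x,r)=\mu(B_\rho(x,r))$, then \eqref{size} is the classical integral size condition.

Write $\langle f,g\rangle=\int fg\,d\mu$, and let $T^*$ denote the transpose of $T$. An operator $T$ has kernel $K$ if $\langle Tf,g\rangle=\iint K(x,y)f(y)g(x)\,d\mu(y)\,d\mu(x)$ whenever $f$ and $g$ are bounded and have bounded supports at a positive distance. Multiplication by $m$ is denoted by $M_m$.

\subsection{BMO and weak boundedness}
Fix $\kappa>1$. Let $\|f\|_{BMO^1_\kappa}$ and $\|T\|_{WBP_\kappa}$ be the best constants in the inequalities
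\[
\inf_{c\in\C}\int_B|f-c|\,d\mu\le C\mu(\kappa B),\qquad|\langle T1_B,1_B\rangle|\le C\mu(\kappa B),
\]
where $B$ ranges over all $\rho$-balls. For bounded $b$, the function $Tb$ is defined on a ball $B$ with centre $z$, modulo constants, as
\[
T(b1_E)(x)+\int_{X\setminus E}(K(x,y)-K(z,y))b(y)\,d\mu(y),
\]
where $E\supset C_KB$ is any bounded Borel set. The integral is bounded by \eqref{horm}.

\subsection{Implicit constants}
The constants in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $A(\cdot)$, $C_\lambda$, $C_K$, $\kappa$ and the number $a>0$ below. Any other dependence is indicated.

\begin{thm}\label{global}
Let $(X,\rho)$ be a separable regular quasimetric space with an upper doubling measure $\mu$, and let $T$ be a bounded operator on $L^2(\mu)$ with a H\"ormander kernel. Suppose that $|b_i|\le1$ and $|\int_Bb_i\,d\mu|\ge a\mu(B)$ for $i=1,2$ and all balls $B$. Put
\[
\TT=\|Tb_1\|_{BMO^1_\kappa}+\|T^*b_2\|_{BMO^1_\kappa}+\|M_{b_2}TM_{b_1}\|_{WBP_\kappa}.
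\]
Then $T=T_0+M_m$, where $m\in L^\infty(\mu)$ and
\[
\|T_0\|_{L^p(\mu)\to L^p(\mu)}\lesssim_p\TT+1,\qquad1<p<\infty.
\]
If $X$ is geometrically doubling, then $T$ itself satisfies this estimate, with a constant that also depends on the geometric doubling constant.
\end{thm}

\begin{thm}\label{local}
Let $X$, $\mu$ and $T$ be as in Theorem \ref{global}. Suppose that for each ball $B$ there are functions $b_B$ and $b_B^*$ such that $|b_B|,|b_B^*|\le1_B$,
\[
\Big|\int b_B\,d\mu\Big|,\ \Big|\int b_B^*\,d\mu\Big|\ge a\mu(B),\qquad\int_B(|Tb_B|+|T^*b_B^*|)\,d\mu\le\TT\mu(\kappa B).
\]
Then the conclusions of Theorem \ref{global} hold with this $\TT$.
\end{thm}

\begin{rem}
\begin{itemize}
\item[(i)] The standard kernels of \cite{HM} satisfy \eqref{size} and \eqref{horm}, and so do their Dini analogues; one sums over annuli. Both forms of accretivity in \cite{HM} imply ours after a normalization, and $BMO^2_\kappa\subset BMO^1_\kappa$. Hence Theorem \ref{global} contains \cite[Theorem 2.10]{HM}. As in that result, the boundedness of $T$ is a qualitative assumption.
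\item[(ii)] The testing conditions are necessary. In Theorem \ref{global} one has $\TT\lesssim\|T\|+1$, by splitting $b_i$ into its parts inside and outside $\kappa B$. In Theorem \ref{local} one can take $b_B=b_B^*=1_B$.
\item[(iii)] By Section \ref{sec:sharp}, Theorem \ref{global} becomes false if one omits $M_m$, or replaces the right side of \eqref{size} by a constant, or assumes \eqref{horm} only on average, or drops the regularity of $\rho$.
\end{itemize}
\end{rem}

\section{Reduction to doubling balls of a metric}\label{sec:red}

By Mac\'ias and Segovia \cite{MS}, $\rho\sim d^\gamma$ for a metric $d$ and some $\gamma\ge1$. From now on $B(x,r)$ is an open $d$-ball. By separability the complement of the support of $\mu$ is a null set, and we discard it. Fix $D>\gamma\log_2C_\lambda$ and let
\[
\lambda_d(x,r)=\sup_{t\ge r}\,(r/t)^D\mu(B(x,t)).
\]
Then $\mu(B(x,r))\le\lambda_d(x,r)\lesssim\lambda(x,r^\gamma)$ and $\lambda_d(x,r)\le\lambda_d(x,tr)\le t^D\lambda_d(x,r)$ for $t\ge1$. Moreover, $\lambda_d(x,r)\sim\lambda_d(y,r)$ if $d(x,y)\lesssim r$.

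Let $r_j=\delta^j$, where $\delta\le1/1000$ is small enough in terms of $A(\cdot)$, $C_K$ and $\kappa$, and put
\[
\theta_j(x)=\mu(B(x,r_j))/\lambda_d(x,r_j)\le1.
\]
Call $(x,j)$ \emph{doubling} if $\mu(B(x,r_{j-1}))\le2\delta^{-D}\mu(B(x,r_j))$. If this fails, then $\theta_j(x)\le\theta_{j-1}(x)/2$. Thus
\begin{align}
\theta_j(x)&\le2^{i-j}\theta_i(x)&&\text{if none of $(x,i+1),\dots,(x,j)$ is doubling},\label{gap}\\
\theta_j(x)&\lesssim\theta_{j-1}(z)&&\text{if $d(x,z)\le2r_j$}.\label{near}
\end{align}

We use Vitali's lemma in the following form. Let $t>0$, and consider a set of pairs $(x,k)$ with $k$ bounded below. One can select countably many of them, say $(z,j)$, so that the balls $B(z,tr_j)$ are disjoint and each $(x,k)$ has a selected $(z,j)$ with $j\le k$ and $d(x,z)<2tr_j$. To see this, choose maximal disjoint families one scale at a time.

Let $\eta$ equal $1$ on $[0,c_0]$, vanish on $[2c_0,\infty)$, and be linear in between. Here $c_0\le1/2$ is so small that $d(x,y)<2c_0r$ implies $B_\rho(x,2\rho(x,y))\subset B(x,r)$. Set
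\[
K_j(x,y)=K(x,y)\big[\eta(d(x,y)/r_j)-\eta(d(x,y)/r_{j+1})\big],
\]
and denote the integral operator by the same symbol. This kernel vanishes for $d(x,y)\ge r_j$, and both $K_j$ and $K_j^*$ satisfy
\begin{gather}
\int|K_j(x,y)|\,d\mu(y)\lesssim\theta_j(x),\label{sizej}\\
\sum_{j\le k}\int|K_j(x,y)-K_j(x',y)|\,d\mu(y)\lesssim1\quad\text{if }d(x,x')\le r_{k-1}.\label{hormj}
\end{gather}
The first bound follows from \eqref{size}, and it takes care of the last $O(1)$ terms in the second. In the other terms, the differences of $K$ are summed by \eqref{horm}, and those of the cutoffs contribute $\lesssim\sum_jd(x,x')/r_j\lesssim1$.

Let $\NN=\inf_{m\in L^\infty}\|T-M_m\|_{L^2\to L^2}$. For $0<\epsilon<1$ we write
\[
\TT_\epsilon=\TT+\epsilon\NN+C(\epsilon),
\]
with a suitably large $C(\epsilon)\ge1$. Implicit constants will not depend on $\epsilon$. The testing hypotheses are used only through the next lemma.

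\begin{lem}\label{test}
Assume the hypotheses of Theorem \ref{global} or \ref{local}. There is $C_0\ge1$, independent of $\delta$, such that every doubling pair $(z,j)$ has a function $b_{z,j}$ with $|b_{z,j}|\le1_{B(z,C_0r_j)}$,
\[
\int b_{z,j}\,d\mu\ge a\mu(B(z,r_j)),\qquad\int_{B(z,r_{j-1})}|Tb_{z,j}|\,d\mu\lesssim\TT_\epsilon\,\mu(B(z,r_j)).
\]
There is a similar function $b_{z,j}^*$ for $T^*$.
\end{lem}

\begin{proof}
Take $t_0\sim r_j^\gamma$ with $B(z,r_j)\subset B_\rho(z,t_0)$ and $B_\rho(z,4t_0)\subset B(z,C_0r_j)$. As $\delta$ is small, $\hat B=B(z,r_{j-1})$ contains $B_\rho(z,4\kappa C_Kt_0)$. By pigeonholing, some $B=B_\rho(z,t)$ with $t_0\le t\le2t_0$ satisfies $\mu((1+\epsilon^2)B\setminus B)\lesssim\epsilon^2\mu(B)$. By regularity, $B$ is at distance at least $c(\epsilon)r_j$ from the complement of $(1+\epsilon^2)B$. Use the definition of $\NN$ on the thin annulus and \eqref{size} outside it. This gives
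\begin{equation}\label{annulus}
|\langle Tf,g\rangle|+|\langle Tg,f\rangle|\lesssim\TT_\epsilon\,\mu(B)\quad\text{if }|f|\le1_B,\ |g|\le1_{\hat B\setminus B}.
\end{equation}
In the case of Theorem \ref{local} we can therefore take $b_B$, multiplied by a unimodular constant.

In the case of Theorem \ref{global}, we have $\int_B|T(b_11_{\hat B})-c|\,d\mu\lesssim(\TT+1)\mu(B)$ for some $c$. By \eqref{annulus}, $\int_B|T(b_11_B)-c|\,d\mu\lesssim\TT_\epsilon\mu(B)$. Pairing with $b_21_B$ and using weak boundedness, we get $|c|\lesssim\TT_\epsilon$. So, by \eqref{annulus} again, a unimodular multiple of $b_11_B$ will do.
\end{proof}

By Vitali's lemma, the maximal operator
\[
\mathcal Mf(x)=\sup_{l:\,(x,l)\text{ doubling}}\frac1{\mu(B(x,r_l))}\int_{B(x,C_0r_l)}|f|\,d\mu
\]
is of weak type $(1,1)$. We use it in a Cotlar inequality of the kind found in \cite{HN}.

\begin{lem}\label{cotlar}
Let $b=b_{z,i}$ and $b^\#=\sup_{i\le k\le l}|\sum_{j=k}^lK_jb|$. Then $b^\#$ vanishes outside $B(z,2C_0r_i)$, and $\mu(b^\#>t)\lesssim t^{-1}\TT_\epsilon\,\mu(B(z,r_i))$ for $t>0$.
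\end{lem}

\begin{proof}
Let $x\in B(z,2C_0r_i)$. By \eqref{gap} and \eqref{sizej}, up to $O(1)$ it suffices to bound $S=\sum_{j=i}^lK_jb(x)$ when $(x,l)$ is doubling. Put $B'=B(x,r_{l-1})$. By \eqref{horm} and \eqref{sizej}, $T(b1_{X\setminus B'})=S+O(1)$ on $B(x,C_0r_l)$. Pairing with $b_{x,l}^*$ gives
\[
|S|\,\mu(B(x,r_l))\lesssim\mu(B')+\int_{B(x,C_0r_l)}|Tb|\,d\mu+\int_{B'}|T^*b^*_{x,l}|\,d\mu.
\]
Hence $b^\#\lesssim\TT_\epsilon+\mathcal M(1_{B(z,r_{i-1})}Tb)$ on $B(z,2C_0r_i)$, and the claim follows.
\end{proof}

\section{A martingale inequality}\label{sec:mart}

This section is purely probabilistic. Let $n\in\N$, and let $(\F_t)_{0\le t\le n}$ be a filtration satisfying the usual conditions. A \emph{gauge} is a continuous random function $v(a,b)\ge0$, $0\le a\le b\le n$, with the following properties. The variable $v(a,b)$ is $\F_b$-measurable, and for $a\le b\le c$,
\begin{equation}\label{gauge1}
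v(a,b)^3+v(b,c)^3\le v(a,c)^3,\qquad v(a,c)\le v(a,b)+v(b,c).
\end{equation}
Moreover, there is a continuous adapted non-decreasing process $Q$, with $Q_0=0$, such that for all stopping times $\sigma\le\tau$,
\begin{equation}\label{gauge2}
\E[v(\sigma,\tau)^2\mid\F_\sigma]\le\E[Q_\tau-Q_\sigma\mid\F_\sigma]\le1.
\end{equation}
For a stopping time $\sigma$ and $s\ge0$, put $\sigma[s]=\inf\{t\ge\sigma:v(\sigma,t)\ge s\}\wedge n$.

\begin{prop}\label{key}
Let $v$ be a gauge, and let $Z_0,\dots,Z_{n-1}$ be bounded $\F_n$-measurable random variables in a separable Banach space. Suppose that there are $\F_k$-measurable variables $Z_{j,k}$, $j\le k$, such that almost surely
\begin{equation}\label{ell1}
\sum_{j\le k}\|Z_j-Z_{j,k}\|\le1,\qquad k=0,\dots,n.
\end{equation}
Write $w_j(\tau)=\|Z_j-\E[Z_j\mid\F_\tau]\|$ and $c(s)=\sum_j\E w_j(j[s])$. Then
\[
\sum_{s\in2^\Z}s^2c(s)\le C
\]
with an absolute constant $C$.
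\end{prop}

\begin{proof}
Put $Z_{j,t}=Z_{j,\lfloor t\rfloor}$ for real $t\ge j$. If $E\in\F_\tau$ and $Z'$ is $\F_\tau$-measurable on $E$, then
\begin{equation}\label{best}
\E[1_Ew_j(\tau)]\le2\E[1_E\|Z_j-Z'\|].
\end{equation}
In particular, $\E w_j(\tau)\le2\E w_j(\sigma)$ if $\sigma\le\tau$.

The \emph{grid of mesh $s$} consists of the stopping times $\sigma_i=0$ for $i\le0$ and $\sigma_{i+1}=\sigma_i[s]$ for $i\ge0$. Let $\nu$ be the first index with $\sigma_\nu=n$. Then $v(\sigma_i,\sigma_{i+1})\le s$, with equality for $0\le i<\nu-1$. Hence
\[
\E(\nu-1)\le s^{-2},\qquad\nu-1\le s^{-3}v(0,n)^3.
\]
For $0\le j<n$, define $i(j)$ by $\sigma_{i(j)}\le j<\sigma_{i(j)+1}$. This index is $\F_j$-measurable. Therefore the times indexed by $i(j)+q$ below, all of which are at least $j$, are stopping times.

\emph{Step 1: single scales.} We have $\sigma_{i(j)+1}\le j[2s]$ and $w_j(n)=0$. So \eqref{best} and \eqref{ell1} give $c(2s)\le2\E(\nu-1)$, and thus $s^2c(s)\le8$ for all $s$. In the grid of mesh $2$, each step stops short of $n$ with conditional probability at most $1/4$, and $v(0,n)\le2\nu$. Hence $\E v(0,n)^3\lesssim1$ and $c(s)\lesssim s^{-3}$, which disposes of the scales $s>1$.

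It remains to bound $W=\sum_{s\in\mathcal S}s^2c(s)$, where $\mathcal S=\{1,\frac12,\dots,2^{-l}\}$, uniformly in $l$. For $q\in2^\Z$ we have
\begin{equation}\label{shift}
\sum_{s\in\mathcal S}s^2c(qs)=q^{-2}W+O_q(1).
\end{equation}

\emph{Step 2: a monotone function of intervals.} Define
\[
G(a,b)=\max_{a\le t\le b}\sum_{a\le j<t}\|Z_j-Z_{j,t}\|,\qquad e(a,b;\tau)=\sum_{a\le j<b}w_j(\tau).
\]
Then $0\le G\le1$, and $G$ increases with the interval. Let $G_\tau$ be defined like $G$, with $\E[Z_j\mid\F_\tau]$ in place of $Z_j$. For stopping times $a\le b\le\tau$, the variable $G_\tau(a,b)$ is $\F_\tau$-measurable and differs from $G(a,b)$ by at most $e(a,b;\tau)$. With $J=2^{10}$, put
\[
\Theta_s=s^2\,\E\sum_{0\le i<\nu}\big[G(\sigma_{i-J},\sigma_{i+2})-G(\sigma_i,\sigma_{i+1})\big],\qquad\Theta=\sum_{s\in\mathcal S}\Theta_s.
\]
Note that $0\le\Theta_s\le1+s^2$. We claim that
\begin{equation}\label{WTheta}
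W\lesssim\Theta+1.
\end{equation}

Let $\tau_i=\sigma_{i+1}[Js]$, and let $t_i$ be an $\F_{\tau_i}$-measurable maximizer in $G_{\tau_i}(\sigma_i,\sigma_{i+1})$. Using $t=t_i$ in the definition of $G(\sigma_{i-J},\sigma_{i+2})$, we find
\[
\sum_{\sigma_{i-J}\le j<\sigma_i}\|Z_j-Z_{j,t_i}\|\le G(\sigma_{i-J},\sigma_{i+2})-G(\sigma_i,\sigma_{i+1})+2e(\sigma_i,\sigma_{i+1};\tau_i).
\]
Integrate over the event $\{i<\nu\}$, outside which $w_j(\tau_i)=0$. By \eqref{best},
\[
\sum_{i\ge0}\E e(\sigma_{i-J},\sigma_i;\tau_i)\le2s^{-2}\Theta_s+4\sum_{i\ge0}\E e(\sigma_i,\sigma_{i+1};\tau_i).
\]
On the left, $j$ occurs for $i=i(j)+1,\dots,i(j)+J$, and then $\tau_i\le j[4Js]$. On the right, it occurs for $i=i(j)$, and then $\tau_i\ge j[Js]$. Therefore
\[
\tfrac12J\,c(4Js)\le2s^{-2}\Theta_s+8c(Js).
\]
By \eqref{shift}, $W/(32J)\le2\Theta+8W/J^2+O(1)$, and this proves \eqref{WTheta}.

\emph{Step 3: changing the scale.} Let $g_u(t)=G(a,t)$, where $a\ge0$ is the smallest number with $v(a,t)\le u$. This is non-decreasing in $u$. Let $q\in2^\Z$, and for each $s$ choose at most one point $t_i$ from each non-empty interval $[\sigma_i,\sigma_{i+1})$. Then
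\begin{equation}\label{change}
\sum_{s\in\mathcal S}s^2\,\E\sum_i\big[g_{2qs}(t_i)-g_{qs}(t_i)\big]\lesssim_q\Theta+1.
\end{equation}
Indeed, let $u=qs$, let $(\sigma'_k)$ be the grid of mesh $u/2$, and let $\sigma'_{k+1}\le t<\sigma'_{k+2}$. If $k=-1$, then $g_{2u}(t)=g_u(t)$. If $k\ge0$, then $v(\sigma'_k,t)\le u$, and either $\sigma'_{k-J}=0$ or $v(\sigma'_{k-J},t)\ge J^{1/3}u/2>2u$. Thus
\[
g_{2u}(t)-g_u(t)\le G(\sigma'_{k-J},\sigma'_{k+2})-G(\sigma'_k,\sigma'_{k+1}).
\]
By \eqref{gauge1}, each $k$ arises from at most $q^3+2$ of the points $t_i$. So the term of \eqref{change} with index $s$ is $\lesssim_q\Theta_{qs/2}$, and \eqref{change} follows.

\emph{Step 4: the bound for $\Theta$.} Let $M>2J$ be a large power of $8$, and let $V_i=(\sigma_{i-M-J},\sigma_{i-M+2})$. Shifting the index by $M$ in the positive terms of $\Theta_s$, we obtain
\[
\Theta_s\le(M+1)s^2+s^2\,\E\sum_{0\le i<\nu-1}\Gamma_i,\qquad\Gamma_i=\big(G(V_i)-G(\sigma_i,\sigma_{i+1})\big)_+.
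\]
Now let $\tau_i=\sigma_i[s/2]$. For a small $\varepsilon>0$, consider the event
\[
F_i=\{\sigma_{i+1}<n,\ Q_{\sigma_{i+1}}-Q_{\tau_i}<\varepsilon s^2\}.
\]
On $F_i$ we have $v(\tau_i,\sigma_{i+1})\ge s/2$. Apply \eqref{gauge2} from $\tau_i$ until $Q$ has grown by $\varepsilon s^2$. Chebyshev's inequality gives $\mathbb P(F_i\mid\F_{\tau_i})\le4\varepsilon$.

If $i<\nu-1$ and $\tau_i\le t\le\sigma_{i+1}$, then $\Gamma_i\le g_{2Ms}(t)-g_{s/4}(t)$. Hence
\begin{equation}\label{slow}
\sum_{s\in\mathcal S}s^2\,\E\sum_{0\le i<\nu-1}1_{F_i^c}\Gamma_i\le\frac1\varepsilon\,\E\int_0^n\sum_{s\in\mathcal S}(g_{2Ms}-g_{s/4})\,dQ\le\frac{\log_2(8M)}\varepsilon,
\end{equation}
since the inner sum telescopes.

To treat $F_i$, put $t_{i,p}=\sigma_i[ps/(4M)]$ for $0\le p\le M$, and
\[
\Xi_i=1_{\{\tau_i<n\}}\frac1M\sum_{p=1}^M\big(G(V_i)-G(t_{i,p-1},t_{i,p})\big)_+.
\]
Then $\Gamma_i\le\Xi_i$ on $F_i$. When $\tau_i<n$, the $p$th term is at most $(g_{2Ms}-g_{s/(8M)})(t_{i,p})$. So \eqref{change} gives
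\begin{equation}\label{Xi}
\sum_{s\in\mathcal S}s^2\sum_{i\ge0}\E\Xi_i\lesssim_M\Theta+1.
\end{equation}
Replacing $G$ by $G_{\tau_i}$ makes $\Xi_i$ measurable with respect to $\F_{\tau_i}$, and changes it by at most
\[
e_i=e(V_i;\tau_i)+M^{-1}e(\sigma_i,t_{i,M};\tau_i).
\]
Therefore $\E[1_{F_i}\Xi_i]\le4\varepsilon\E\Xi_i+2\E e_i$.

A given $j$ occurs in $e(V_i;\tau_i)$ for the $J+2$ indices with $M-1\le i-i(j)\le M+J$. For these, $\tau_i\ge j[M^{1/3}s/2]$ by \eqref{gauge1}. It occurs in the second part of $e_i$ only for $i=i(j)$, on an event in $\F_j$ on which $\tau_i\ge j[s/4]$. By \eqref{best} and \eqref{shift},
\[
\sum_{s\in\mathcal S}s^2\sum_{i\ge0}\E e_i\lesssim M^{-2/3}W+O_M(1).
\]
Together with \eqref{WTheta}, \eqref{slow} and \eqref{Xi}, this yields
\[
\Theta\le C(M,\varepsilon)+\big(C(M)\varepsilon+CM^{-2/3}\big)\Theta.
\]
Choose first $M$ and then $\varepsilon$. Since $\Theta$ is finite, we get $\Theta\lesssim1$ and hence $W\lesssim1$.
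\end{proof}

\begin{lem}\label{rough}
Let $\xi$ be a continuous martingale in $\R^k$ whose total quadratic variation satisfies $\E[\langle\xi\rangle_n-\langle\xi\rangle_\sigma\mid\F_\sigma]\le C_1$ for all stopping times $\sigma$. Then there is a gauge $v$ such that, with the It\^o integral,
\[
|\xi_b-\xi_a|+\Big|\int_a^b(\xi_t-\xi_a)\otimes d\xi_t\Big|^{1/2}\lesssim_{k,C_1}v(a,b).
\]
\end{lem}

\begin{proof}
The martingale and its L\'evy area form a continuous path in the free nilpotent group of step two. Let $V(a,b)$ be its $3$-variation on $[a,b]$ in the Carnot--Carath\'eodory metric. Friz and Victoir \cite{FV1} proved that $\E V(0,n)^2\lesssim_k\E\langle\xi\rangle_n$ for every continuous local martingale. Applying this to $1_E(\xi_{t\wedge\tau}-\xi_{t\wedge\sigma})$, $E\in\F_\sigma$, gives the conditional version on $[\sigma,\tau]$. The function $V$ is continuous and satisfies \eqref{gauge1}; see \cite[Chapter 5]{FV2}. Take for $v$ a small multiple of $(V(a,b)^3+(\langle\xi\rangle_b-\langle\xi\rangle_a)^{3/2})^{1/3}$, and for $Q$ a multiple of $\langle\xi\rangle$. The It\^o integral is a linear combination of the area, the tensor square of the increment and the bracket, so it is $\lesssim v^2$.
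\end{proof}

\section{Selection of test functions and suppression}\label{sec:sel}

We shall bound sums of consecutive operators $K_j$ uniformly. The value of $r_0$ plays no role, so we relabel and assume that the indices satisfy $0\le j<n$.

A \emph{height} is a non-negative $1$-Lipschitz function with bounded support. Let $\chi(t)=\min(1,(t-20)_+)$. For a height $R$, put
\[
T^Rf(x)=\sum_{0\le j<n}\chi(R(x)/r_j)K_jf(x).
\]
The proof of the following proposition occupies this section and the next two.

\begin{prop}\label{main}
For every height $R$ there is a height $\Phi\le R$ such that $\mu(\Phi>0)\le\frac12\mu(R>0)$ and
\[
|\langle(T^R-T^\Phi)f,g\rangle|\lesssim\TT_\epsilon\,\mu(R>0)\quad\text{whenever }|f|,|g|\le1.
\]
\end{prop}

Let $a_1>0$ be a small constant. We call a doubling pair $(x,j)$ \emph{good for $b$} if there is a $(2/r_j)$-Lipschitz function $\psi$ with
\[
0\le\psi\le1_{B(x,4r_j)},\qquad\Big|\int\psi b\,d\mu\Big|\ge a_1\mu(B(x,r_j)).
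\]

\begin{lem}\label{select}
For every height $R$ there are a function $b$ with $|b|\le1$ and a height $R'\le R$ with the following properties.
\begin{itemize}
\item[(i)] $\mu(R'>0)\le(1-c)\mu(R>0)$, where $c\gtrsim1$.
\item[(ii)] Every doubling pair $(x,j)$ with $R'(x)<r_j\le\delta R(x)$ is good for $b$.
\item[(iii)] The set of points $x$ such that $|\sum_{j=i}^kK_jb(x)|>t$ for some $i\le k$ with $r_i\le R(x)$ has measure $\lesssim t^{-1}\TT_\epsilon\,\mu(R>0)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\mathcal P$ be the set of doubling pairs $(x,j)$ with $0\le j<n$ and $r_j\le\delta R(x)$. Let $i(x)$ be the least $j$ with $(x,j)\in\mathcal P$, if there is one. Apply Vitali's lemma with $t=2C_0$ to the pairs $(x,i(x))$. Summing over the selected points $z$, set
\[
b=\sum_zb_{z,i(z)},\qquad m_0=\sum_z\mu(B(z,r_{i(z)})).
\]
Then $|b|\le1_{\{R>0\}}$ and $\int b\,d\mu\ge am_0$. Let $R'(x)=\sup(r_j-d(x,y))_+$, where $(y,j)$ runs over the pairs in $\mathcal P$ which are not good for $b$; an empty supremum is zero. This is a height, $R'\le R$, and (ii) holds. The set $\{R'>0\}$ is covered by the balls $B(z,5C_0r_{i(z)})$, so $\mu(R'>0)\lesssim m_0$.

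Apply Vitali's lemma with $t=1$ to the pairs which define $R'$. For each selected pair $(y,j)$, let $\eta_y=\min(1,(4-d(\cdot,y)/r_j)_+)$. Then $\Psi=\sup_y\eta_y$ equals $1$ on $\{R'>0\}$. Order any finite subfamily by increasing $j$. Its maximum is the sum of the functions
\[
\psi_y=\max_{y'\le y}\eta_{y'}-\max_{y'<y}\eta_{y'},
\]
which are $(2/r_j)$-Lipschitz and satisfy $0\le\psi_y\le\eta_y$. Since the pairs are not good, we get in the limit
\[
\Big|\int\Psi b\,d\mu\Big|\le a_1\sum_y\mu(B(y,r_j))\le a_1\mu(R'>0)\le am_0/2,
\]
if $a_1$ is small enough. Consequently
\[
\mu(R>0,\,R'=0)\ge\Big|\int(1-\Psi)b\,d\mu\Big|\ge am_0/2\gtrsim\mu(R'>0),
\]
which is (i).

For (iii), let $R(x)>0$, and let $j_x$ be the least $j\ge0$ with $r_j\le\delta R(x)$. At the cost of one term we consider only $j\ge j_x$. Split $K_jb(x)$ according to whether $i(z)\le j$ or $i(z)>j$. The partial sums of the first parts are bounded by $\sum_zb^\#_{z,i(z)}(x)$. These functions have disjoint supports, and Lemma \ref{cotlar} applies to them.

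If the second part is non-zero, there is a point $z$ with $d(x,z)<2r_j$ and $i(z)>j$. Then $R(z)\ge r_{j_x}$, so none of $(z,j_x+1),\dots,(z,j)$ is doubling. By \eqref{sizej}, \eqref{near} and \eqref{gap}, the second part is $\lesssim2^{j_x-j}$. This sums to $O(1)$, and (iii) follows.
\end{proof}

Fix $R$ and let $\Omega=\{R>0\}$. Iterating the lemma $L\lesssim1$ times, we obtain heights $R=R_0\ge R_1\ge\dots\ge R_L$ with $\mu(R_L>0)\le\mu(\Omega)/8$, and functions $b^0,\dots,b^{L-1}$. Here $b^l$ belongs to the pair $R_l,R_{l+1}$. From now on $b$ denotes the vector $(b^l)_{l<L}$. The same construction for $T^*$ gives $R_l^*$ and $b^*$. In general, a star will mark the counterpart of an object for the transposed operator.

Call $(y,k)$ bad if $|\sum_{j=i}^kK_jb^l(y)|>t$ for some $l$ and some $i\le k$ with $r_i\le\delta R_l(y)$, or if the starred version of this holds. Let $\Phi_0(x)=\sup(r_k-d(x,y))_+$, taken over the bad pairs. If $d(x,y)<r_k$, then $r_i\le R_l(x)$, and by \eqref{hormj} the sum changes by $O(1)$ when $y$ is replaced by $x$. So Lemma \ref{select}(iii) gives $\mu(\Phi_0>0)\le\mu(\Omega)/4$ for a suitable $t\sim\TT_\epsilon$. We define
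\[
\Phi=\max(\Phi_0,R_L,R_L^*).
\]
This is a height, $\Phi\le R$, and $\mu(\Phi>0)\le\mu(\Omega)/2$.

We have $T^R-T^\Phi=\sum_j\tK_j$, where
\[
\tK_j(x,y)=\big[\chi(R(x)/r_j)-\chi(\Phi(x)/r_j)\big]K_j(x,y).
\]
These kernels vanish outside $\Omega\times\Omega$. The bracket is $(2/r_j)$-Lipschitz, so $\tK_j$ and $\tK_j^*$ still satisfy \eqref{hormj}. They also satisfy \eqref{sizej}, with $\theta_j$ replaced by
\[
\tilde\theta_j=\theta_j1_{\{\delta\Phi<r_j\le R\}}.
\]

Define $\C^L$-valued functions $\zeta_j$ and $u_j$ by
\[
\zeta_j^l=\chi(R_l/r_{j+1})\tK_jb^l,\qquad u_j=\sum_{j\le i<n}\zeta_i.
\]
Then $|\zeta_j|\lesssim\tilde\theta_j$, and $\zeta_j^l=\tK_jb^l$ wherever $R_l\ge r_j$. Moreover,
\begin{equation}\label{ubound}
|u_j|\lesssim\TT_\epsilon,\qquad\sum_{j\le k}|\zeta_j(x)-\zeta_j(x')|\lesssim1\quad\text{if }d(x,x')\le r_{k-1}.
\end{equation}
The second bound follows from \eqref{hormj}. For the first, note that $\zeta_j^l(x)=K_jb^l(x)$ when $\Phi(x)<r_j\le\delta R_l(x)$, and that no such pair $(x,j)$ is bad. Only $O(1)$ other indices $j$ have $\zeta^l_j(x)\ne0$. The same holds for $\zeta_j^*$ and $u_j^*$, because the bracket equals $1$ on all of $B(x,r_j)$ when $\Phi(x)<r_j\le\delta R(x)$.

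\section{A Markov chain adapted to the kernel}\label{sec:chain}

We now work on $\Omega$. Multiplying $\mu$ and $K$ by reciprocal constants, we assume that $\mu(\Omega)=1$. Let
\[
\pi_j(x,y)=c\Big[|\tK_j(x,y)|+|\tK_j(y,x)|+1_{\{d(x,y)<4r_j\}}\Big(\frac1{\lambda_d(x,r_j)}+\frac1{\lambda_d(y,r_j)}\Big)\Big],
\]
where $c\sim1$ is such that $\int\pi_j(x,y)\,d\mu(y)\le1/2$. Define
\begin{gather*}
P_jh(x)=h(x)+\int_\Omega\pi_j(x,y)(h(y)-h(x))\,d\mu(y),\\
H_n=I,\qquad H_j=H_{j+1}^3P_jH_{j+1}^3.
\end{gather*}
These are self-adjoint Markov operators on $L^2(\Omega)$ with spectrum in $[0,1]$. By induction, $H_j$ moves points by at most $5r_j$. Write $\EE_j(h)=\langle(I-H_j)h,\bar h\rangle$.

\begin{lem}\label{energy}
For $j\le i$ we have
\[
\EE_i(H_jh)\le3^{j-i}\EE_j(h),\qquad\iint\pi_j(x,y)|h(x)-h(y)|^2\,d\mu(x)\,d\mu(y)\le4\EE_j(h).
\]
\end{lem}

\begin{proof}
Let $H=H_{j+1}$ and $h'=H^3h$. Then $\EE_j(h)=E_1+E_2$, where
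\[
E_1=\|h\|_2^2-\|h'\|_2^2\ge\|h-h'\|_2^2,\qquad E_2=\langle(I-P_j)h',\bar h'\rangle\ge\|(I-P_j)h'\|_2^2.
\]
Hence $\langle(I-P_j)h,\bar h\rangle\le2\EE_j(h)$, which is the second claim.

On $[0,1]$ we have $(1-x)x^{10}\le(1-x^6)/6$ and $(1-x)x^4\le1/6$. By the spectral theorem,
\[
\EE_{j+1}(H^2P_jh')\le2\EE_{j+1}(H^5h)+2\EE_{j+1}(H^2(I-P_j)h')\le(E_1+E_2)/3.
\]
Since $H_jh=H_{j+1}(H^2P_jh')$, the first claim follows by induction on $i-j$. The case $i=j$ is clear.
\end{proof}

Let $Y_0,\dots,Y_n$ be the Markov chain in which $Y_0$ has law $\mu|_\Omega$ and the step from $Y_j$ to $Y_{j+1}$ is given by $H_j$. Write $Y=Y_n$. Each $Y_j$ has law $\mu|_\Omega$, and $d(Y,Y_j)\le6r_j$. With $S_j=H_j\cdots H_{n-1}$, and $S_j=I$ for $j\ge n$, we have
\[
\E[h(Y)\mid Y_0,\dots,Y_j]=S_jh(Y_j),\qquad\EE_j(h)=\tfrac12\E|h(Y_{j+1})-h(Y_j)|^2.
\]

For any sequence we write $\Delta F_j=F_j-F_{j-1}$, with $F_{-1}=0$. A sequence of functions $F_j$ on $\Omega$ is \emph{tame} if $|F_j|\lesssim1$ and there are numbers $\alpha_j$ with
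\[
\sum_j\alpha_j^2\lesssim1,\qquad\|\Delta F_j\|_2\le\alpha_j,\qquad\EE_i(F_j)\le3^{j-i}\alpha_j^2\quad(i\ge j).
\]
For such a sequence, summation over the steps of the chain and Lemma \ref{energy} give
\begin{equation}\label{tame}
\begin{gathered}
\|F_j(Y)-F_j(Y_j)\|_2\lesssim\alpha_j,\\
\iint\pi_i(x,y)|F_j(x)-F_j(y)|^2\,d\mu(x)\,d\mu(y)\lesssim3^{j-i}\alpha_j^2\qquad(i\ge j).
\end{gathered}
\end{equation}

If $|h|\le1$, then $(S_jh)$ is tame. This follows from Lemma \ref{energy} and
\[
\|\Delta S_{j+1}h\|_2^2\le\EE_j(S_{j+1}h)\le\|S_{j+1}h\|_2^2-\|S_jh\|_2^2.
\]
The sequence $\chi_j^l=\chi(R_l/r_j)$ is also tame. Indeed, it increases with $j$, and for $i\ge j$ a step of length $5r_i$ from $x$ changes it by at most $5\delta^{i-j}1_{\{15r_j\le R_l(x)\le26r_j\}}$. Finally, a fixed Lipschitz function of boundedly many tame sequences is tame.

Accretivity enters through the next lemma, in which $\beta_j=(\chi_j^lS_jb^l)_{l<L}$.

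\begin{lem}\label{accr}
There is $a_2\sim1$ such that
\[
\sum_j\E\big[\tilde\theta_j(Y)1_{\{|\beta_j(Y_j)|<3a_2\}}\big]\lesssim1.
\]
The same holds for $\beta_j^*$.
\end{lem}

\begin{proof}
Apart from $O(L)$ exceptions, every $j$ with $\tilde\theta_j(Y)\ne0$ lies in one of the intervals $\{0\le j<n:R_{l+1}(Y)<r_j\le\delta R_l(Y)\}$. Let $i\le j$ be the largest index in the same interval for which $(Y,i)$ is doubling. By \eqref{gap}, the indices $j$ having no such $i$ contribute $O(L)$.

Otherwise $(Y,i)$ is good for $b^l$. Let $\psi$ be as in the definition. The operator $S_{i+p}$ and its transpose are Markov and move points by at most $6r_{i+p}$, so
\[
\Big|\int\psi\,(S_{i+p}b^l-b^l)\,d\mu\Big|\lesssim\delta^p\mu(B(Y,r_i)).
\]
Thus, for suitable constants $p$ and $a_2$, the average of $|S_{i+p}b^l|$ over $B(Y,4r_i)\subset\Omega$ is at least $4a_2$. We also have $\chi_j^l(Y_j)=1$. So if $|\beta_j(Y_j)|<3a_2$, then
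\[
\theta_j(Y)\le2^{i-j}\theta_i(Y)\lesssim2^{i-j}\int\pi_i(Y,y)|S_{i+p}b^l(y)-S_jb^l(Y_j)|^2\,d\mu(y).
\]
For fixed $i$, $j$ and $l$, the expectation of the right side is $\lesssim2^{i-j}(\alpha_i+\dots+\alpha_{j+p})^2$, by the tameness of $(S_kb^l)$ and \eqref{tame}. The sum over $l$ and $i\le j$ is $O(1)$.
\end{proof}

\subsection{Continuous time}
Fix $f$ and $g$ with $|f|,|g|\le1$. Consider the bounded martingale
\[
\xi_j=(\mathbf f_j,\mathbf g_j,\mathbf b_j,\mathbf b_j^*)=(S_jf,S_jg,S_jb,S_jb^*)(Y_j),
\]
viewed as a real vector. We drop the index when $j=n$, so that $\mathbf f=f(Y)$.

We embed $\xi$ in a continuous martingale by a standard filtering device. Take Brownian motions $W^j$, independent of each other and of the chain. Let $\F_j$ be generated by $Y_0,\dots,Y_j$ and $W^1,\dots,W^j$. For $j-1<t<j$, let $\F_t$ be generated by $\F_{j-1}$ and the observations $o_u=u\Delta\xi_j+W^j_u$ for $u\le(t-j+1)/(j-t)$. By Bayes' formula, observation up to $u$ reweights the conditional law of $\Delta\xi_j$ by a density proportional to $x\mapsto\exp(x\cdot o_u-u|x|^2/2)$. Also $o_u/u\to\Delta\xi_j$ as $u\to\infty$. Therefore $\xi_t=\E[\xi_n\mid\F_t]$ is continuous and agrees with $\xi_j$ at integer times. It remains a martingale after the usual augmentation of the filtration.

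\section{Estimates for the suppressed operator}\label{sec:est}

Let $\vartheta$ be a smooth function with $\vartheta(t)=1/t$ for $t\ge a_2^2$. Define a tame $\C^L$-valued sequence by
\[
F_j^l=\chi_j^l\,\overline{\beta_j^l}\,\vartheta(|\beta_j|^2)\,S_jf,
\]
and put $\varphi_j=F_j(Y_j)$. With the bilinear dot product,
\begin{equation}\label{split}
\mathbf f=\mathbf b\cdot\varphi_j+U_j,\qquad U_j=O_j+e_j,
\end{equation}
where
\[
O_j=(\mathbf f-\mathbf f_j)-(\mathbf b-\mathbf b_j)\cdot\varphi_j,\qquad e_j=\mathbf f_j-\mathbf b_j\cdot\varphi_j.
\]
The variable $e_j$ is bounded, and it vanishes when $|\beta_j(Y_j)|\ge a_2$. Define $F_j^*$, $\varphi_j^*$, $U_j^*$, $O_j^*$ and $e_j^*$ in the same way from $g$ and $b^*$.

Call a sequence of random variables $x_j$ \emph{small} if $\sum_j\E|x_j|^2\lesssim1$, and \emph{summable} if $\sum_j\E|x_j|\lesssim1$. The sequences $\Delta\xi_j$, $\Delta F_j(Y)$, $\Delta\varphi_j$ and $\varphi_j-F_j(Y)$ are small. The increments of $\chi_j^l(Y_j)$ are summable, since only $O(1)$ of them are non-zero along any path.

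Let $x_j$ and $y_j$ be any two of the sequences $1$, $e_j$, $e_j^*$ and the components of $\varphi_j$, $\varphi_j^*$, $\beta_j(Y_j)$, $\beta_j^*(Y_j)$. Each is a fixed smooth function of $\xi_j$ and the cutoffs. By Taylor's formula, for $j\ge1$,
\begin{equation}\label{taylor}
y_j\Delta x_j=\Delta N_j+\text{summable},\qquad N_t=\sum_{j\ge1}y_{j-1}\,p_{j-1}\cdot(\xi_{t\wedge j}-\xi_{t\wedge(j-1)}),
\end{equation}
where $p_{j-1}$ is bounded and $\F_{j-1}$-measurable. Let $v$ be the gauge given by Lemma \ref{rough} for the vector formed by $\xi$ and these boundedly many martingales $N$.

We apply Proposition \ref{key} to
\[
Z_j=\big(\tK_j(Y,\cdot),\ \tK_j(\cdot,Y),\ \zeta_j(Y),\ \zeta_j^*(Y)\big)\in L^1(\Omega)\oplus L^1(\Omega)\oplus\C^{2L},
\]
with $Z_{j,k}$ obtained by putting $Y_k$ in place of $Y$. By \eqref{hormj} and \eqref{ubound}, condition \eqref{ell1} holds up to a constant. Hence
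\begin{equation}\label{cost}
\sum_jW_j\lesssim1,\qquad\text{where }W_j=\sum_{s\in2^\Z}s^2\,\E w_j(j[s]).
\end{equation}

Let $\omega$ and $\omega'$ be independent sample points, and write $Y=Y(\omega)$ and $Y'=Y(\omega')$. For random variables $x$ and $y$, put
\[
\langle x,y\rangle_j=\E[\tK_j(Y,Y')x(\omega')y(\omega)],\qquad\|x\|_{(j)}^2=\E\big[|\tK_j(Y,Y')|\,|x(\omega)-x(\omega')|^2\big].
\]
Then $\|x\|_{(j)}\lesssim\|x\|_2$. We must bound $\sum_j\langle\tK_jf,g\rangle=\sum_j\langle\mathbf f,\mathbf g\rangle_j$. By \eqref{split},
\begin{equation}\label{four}
\langle\mathbf f,\mathbf g\rangle_j=\langle U_j,U_j^*\rangle_j+\langle\mathbf b\cdot\varphi_j,U_j^*\rangle_j+\langle U_j,\mathbf b^*\cdot\varphi_j^*\rangle_j+\langle\mathbf b\cdot\varphi_j,\mathbf b^*\cdot\varphi_j^*\rangle_j.
\end{equation}
Below, $\zeta_j$, $u_j$, $F_j$ and their starred versions are evaluated at $Y$, and $\equiv$ means equality up to $O(\TT_\epsilon)$.

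\subsection{The oscillating parts}
Suppose that $\Xi(\omega,\omega')$ is bounded, and is $\F_j$-measurable in $\omega$ for each $\omega'$. We claim that
\begin{equation}\label{osc}
\begin{gathered}
|\E[\tK_j(Y,Y')O_j^*(\omega)\Xi]|\lesssim W_j+\E[|\tK_j(Y,Y')|\,|\Xi|^2],\\
|\langle O_j,O_j^*\rangle_j|\lesssim W_j.
\end{gathered}
\end{equation}

We have $O_j^*=p\cdot(\xi_n-\xi_j)$ with a bounded $\F_j$-measurable $p$. So $O_j^*=\sum_{s\in2^\Z}O^*_{j,s}$, with bounded partial sums, where $O^*_{j,s}=p\cdot(\xi_{j[2s]}-\xi_{j[s]})$. This piece is $O(s)$ and has mean zero given $\F_{j[s]}$. We may therefore subtract from $\tK_j(Y,\cdot)$ its conditional expectation given $\F_{j[s]}$, and obtain
\begin{equation}\label{piece}
|\E[\tK_j(Y,Y')O^*_{j,s}(\omega)\Xi]|\lesssim s\,\|\Xi\|_\infty\,\E w_j(j[s]).
\end{equation}
For the first claim, apply \eqref{piece} to $\Xi1_{\{|\Xi|\le s\}}$, and use $\sum_{s<|\Xi|}|O^*_{j,s}|\lesssim|\Xi|$ for the rest. For the second, apply it to $\Xi=\sum_{s'\le s}O_{j,s'}(\omega')$, which is $O(s)$. The pairs with $s'>s$ are treated in the same way, with the roles of $\omega$ and $\omega'$ exchanged. This proves \eqref{osc}.

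By Lemma \ref{accr} and \eqref{tame},
\[
\sum_j\E\big[|\tK_j(Y,Y')|(|e_j(\omega')|^2+|e_j^*(\omega)|^2)\big]\lesssim1,\qquad\sum_j\|\varphi_j\|_{(j)}^2\lesssim1.
\]
Use \eqref{osc} with $\Xi=e_j(\omega')$ and with $\Xi=\mathbf b(\omega')\cdot(\varphi_j(\omega')-\varphi_j(\omega))$, and use its transposed version with $\Xi=e_j^*(\omega)$. The terms which contain neither $O_j$ nor $O_j^*$ are handled by the Cauchy--Schwarz inequality. In view of \eqref{cost}, we get
\begin{equation}\label{mixed}
\sum_j\langle U_j,U_j^*\rangle_j\equiv0,\qquad\sum_j\langle\mathbf b\cdot\varphi_j,U_j^*\rangle_j\equiv\sum_j\E[(\zeta_j\cdot\varphi_j)U_j^*].
\end{equation}
Here we used that $\varphi_j^l\ne0$ implies $R_l(Y)\ge r_j$, and so $\tK_jb^l(Y)=\zeta_j^l$. The third term in \eqref{four} is symmetric to the second.

\subsection{The smooth parts}
Fix $j$ and write $\varphi_j=\sum_{i=0}^{j+1}x_i$, where $x_i=\Delta F_i$ for $i\le j$ and $x_{j+1}=\varphi_j-F_j$. Likewise write $\varphi_j^*=\sum_{k=0}^{j+1}x_k^*$. By \eqref{tame}, there are numbers $\alpha_i$, independent of $j$, with $\sum\alpha_i^2\lesssim1$ and
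\[
\|x_i\|_2+\|x_i^*\|_2\lesssim\alpha_i,\qquad\|x_i\|_{(j)}+\|x_i^*\|_{(j)}\lesssim3^{(i-j)/2}\alpha_i.
\]
Again $x_i^l\ne0$ implies $R_l(Y)\ge r_j$. Replacing $x_i(\omega')$ by $x_i(\omega)$, or $x_k^*(\omega)$ by $x_k^*(\omega')$, we therefore have
\begin{align*}
\langle\mathbf b\cdot x_i,\mathbf b^*\cdot x_k^*\rangle_j&=\E[(\zeta_j\cdot x_i)(\mathbf b^*\cdot x_k^*)]+O(\|x_i\|_{(j)}\|x_k^*\|_2)\\
&=\E[(\zeta_j^*\cdot x_k^*)(\mathbf b\cdot x_i)]+O(\|x_i\|_2\|x_k^*\|_{(j)}).
\end{align*}
Use the first line if $i<k$ and the second if $i\ge k$. The total error is
\[
\lesssim\sum_j\Big(\sum_{i\le j+1}3^{(i-j)/4}\alpha_i\Big)^2\lesssim1.
\]

The main terms with $i<k$, summed over $i$, $k$ and $j$, equal
\[
\sum_j\E\big[(u_j\cdot F_{j-1})(\mathbf b^*\cdot\Delta F_j^*)+(\zeta_j\cdot F_j)(\mathbf b^*\cdot(\varphi_j^*-F_j^*))\big].
\]
Both second factors are small. So, by \eqref{ubound}, we may replace $F_{j-1}$ by $\varphi_{j-1}$ and $F_j$ by $\varphi_j$ at the cost $O(\TT_\epsilon)$. The main terms with $i\ge k$ have the same form with the stars exchanged, except that $F_j^*$ and $\varphi_j^*$ appear in the first factors. We replace $F_j^*$ by $\varphi_{j-1}^*$ at the same cost, and then the two groups are exactly symmetric.

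Add the right side of \eqref{mixed} to the first group, and put $V_j=\mathbf g-\mathbf b^*\cdot F_j^*$. Since $\varphi_{-1}=0$ and $u_n=0$, the result is
\[
\sum_j\E\big[(u_j\cdot\varphi_{j-1})(V_{j-1}-V_j)+((u_j-u_{j+1})\cdot\varphi_j)V_j\big]=\sum_j\E[(u_j\cdot\Delta\varphi_j)V_j].
\]
The sequence $V_j-U_j^*$ is small. We have thus shown that
\[
\sum_j\langle\mathbf f,\mathbf g\rangle_j\equiv\Pi+\Pi^*,\qquad\Pi=\sum_j\E[(u_j\cdot\Delta\varphi_j)U_j^*],
\]
where $\Pi^*$ is the symmetric expression.

\subsection{The paraproducts}
Expand $U_j^*=O_j^*+e_j^*$ and apply \eqref{taylor}. The term $j=0$ and the summable errors contribute $O(\TT_\epsilon)$. What remains of $\Pi$ is a sum of boundedly many terms of the forms
\[
\Pi_1=\sum_{j=1}^n\E[u_j\,\Delta N_j\,(h_n-h_j)],\qquad\Pi_2=\sum_{j=1}^n\E[u_j\,\Delta N_j].
\]
Here $u_j$ and $\zeta_j$ stand for single components, and $h$ is $\mathbf g$ or a component of $\mathbf b^*$. In $\Pi_2$ the martingale $N$ comes from $y_j=e_j^*$, so $\Delta N_j=0$ unless $|\beta^*_{j-1}(Y_{j-1})|<a_2$.

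Let $I_j=\int_j^n(N_t-N_j)\,dh_t$. Then
\[
I_{j-1}-I_j=\Delta N_j\,(h_n-h_j)+O(v(j-1,j)^2),
\]
and the error is summable by \eqref{gauge2}. Summation by parts gives
\[
\Pi_1\equiv\E[u_0I_0]-\sum_{j=0}^{n-1}\E[\zeta_jI_j].
\]
The first term is $O(\TT_\epsilon)$, since $|I_0|\lesssim v(0,n)^2$. Split $I_j$ into the integrals over $[j[s],j[2s]]$, $s\in2^\Z$. The partial sums are $\lesssim v(j,n)^2$. Each piece is $O(s^2)$ by Lemma \ref{rough}, and has mean zero given $\F_{j[s]}$. Hence $|\E[\zeta_jI_j]|\lesssim W_j$, and $\Pi_1\equiv0$ by \eqref{cost}.

For $\Pi_2$, cut the integer times into consecutive blocks $(\sigma,\tau]$. A block ends at time $n$, or as soon as the vector $(\beta_j^*(Y_j),N_j)$ is at distance at least $a_2$ from its value at $\sigma$. By \eqref{taylor}, this vector is an $L^2$-bounded martingale plus a process with summable increments. So the expected number of blocks is $O(1)$. On a block,
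\[
\sum_{\sigma<j\le\tau}u_j\Delta N_j=u_\sigma(N_\tau-N_\sigma)-\sum_{\sigma\le j<\tau}\zeta_j(N_\tau-N_j),
\]
and all these differences of $N$ are $O(1)$. The sum vanishes unless $|\beta_j^*(Y_j)|<a_2$ for some $\sigma\le j<\tau$, and in that case $|\beta_j^*(Y_j)|<3a_2$ for all such $j$. Since $|\zeta_j|\lesssim\tilde\theta_j(Y)$, Lemma \ref{accr} gives $\Pi_2\equiv0$.

The same argument applies to $\Pi^*$. Proposition \ref{main} is proved.

\section{Synthesis}\label{sec:syn}

Let $C_*$ be the best constant in $\|T^Rf\|_1\le C_*\mu(R>0)$, over all heights $R$ and all $|f|\le1$. It is finite, since there are only $n$ scales. Proposition \ref{main} gives $C_*\le C\TT_\epsilon+C_*/2$, so $C_*\lesssim\TT_\epsilon$. Taking $R=(28r_i-d(\cdot,z))_+$, we obtain
\begin{equation}\label{ball}
\Big\|\sum_{i\le j<n}K_jf\Big\|_1\lesssim\TT_\epsilon\,\mu(B(z,r_i))\quad\text{if $(z,i)$ is doubling and }|f|\le1_{B(z,6r_i)}.
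\end{equation}
Write $T'=\sum_{0\le j<n}K_j$. We pass from \eqref{ball} to $L^p$ by a variant of Tolsa's Calder\'on--Zygmund decomposition \cite{To2}.

\begin{lem}\label{half}
If $|f|\le1$ and $f$ has bounded support, then there is a function $h$ with bounded support such that
\[
|h|\le1/2,\qquad\|h\|_1\le\|f\|_1,\qquad\|T'(f-h)\|_1\lesssim\TT_\epsilon\|f\|_1.
\]
\end{lem}

\begin{proof}
Call a doubling pair $(z,i)$ with $0\le i<n$ heavy if $\int_{B(z,3r_i)}|f|\,d\mu>\mu(B(z,r_i))/8$. For $z$ in the support of $f$, let $i(z)$ be the least heavy index, or $n$ if there is none. Apply Vitali's lemma with $t=3$. We can then write $f=\sum_zf_z$ over the selected points, where the $f_z$ are disjointly supported and $f_z$ vanishes outside $B(z,6r_{i(z)})$.

Let $k(z)$ be the largest index in $[0,i(z))$ which is doubling at $z$. If there is none, put $h_z=0$. For the other points let $B_z=B(z,r_{k(z)})$, and note that $(z,k(z))$ is not heavy. We define $h_z$ by downward induction on $k=k(z)$:
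\[
A_k=\Big\{\sum_{k(z')>k}|h_{z'}|\le\frac14\Big\},\qquad h_z=\frac{1_{B_z\cap A_k}}{\mu(B_z\cap A_k)}\int f_z\,d\mu.
\]
If $k(z')\ge k$ and $B_{z'}$ meets $B_z$, then $f_{z'}$ vanishes outside $B(z,3r_k)$. So the norms $\|f_{z'}\|_1$ of all such $z'$ add up to at most $\mu(B_z)/8$. By Chebyshev's inequality, $\mu(B_z\cap A_k)\ge\mu(B_z)/2$. The same bound shows that $\sum_{k(z)=k}|h_z|\le1/4$ everywhere. As this sum vanishes outside $A_k$, the function $h=\sum_zh_z$ satisfies $|h|\le1/2$. Clearly $\|h\|_1\le\|f\|_1$.

Write $i=i(z)$ and $k=k(z)$, taking $k=0$ if $k(z)$ is undefined. Then
\[
T'(f_z-h_z)=\sum_{0\le j<k}K_j(f_z-h_z)+\sum_{k\le j<i}K_jf_z+\sum_{i\le j<n}K_jf_z-\sum_{k\le j<n}K_jh_z.
\]
The first sum has $L^1$ norm $\lesssim\|f_z\|_1$ by \eqref{hormj}. So does the second, by \eqref{sizej}, \eqref{near} and \eqref{gap}. The third is empty unless $(z,i)$ is heavy, and then \eqref{ball} bounds it by $C\TT_\epsilon\int_{B(z,3r_i)}|f|\,d\mu$. The fourth is bounded by $C\TT_\epsilon\|f_z\|_1$, again by \eqref{ball}. Summing over $z$ finishes the proof.
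\end{proof}

\begin{proof}[Proof of Theorems \ref{global} and \ref{local}]
Let $1<p<\infty$, and let $C_p$ be the best constant in
\[
|\langle T'f,g\rangle|\le C_p\|f\|_1^{1/p}\|g\|_1^{1/p'}
\]
for boundedly supported $f$ and $g$ with $|f|,|g|\le1$. It is finite by \eqref{sizej}. If $\|f\|_1\le\|g\|_1$, write $f=(f-h)+\frac12(2h)$ with $h$ from Lemma \ref{half}. This gives the inequality with the constant $C\TT_\epsilon+2^{-1/p'}C_p$. Otherwise we argue with $g$ and the transposed operator, and get $C\TT_\epsilon+2^{-1/p}C_p$. Hence $C_p\lesssim_p\TT_\epsilon$.

Thus $T'$ is of restricted weak type $(p,p)$ for every $1<p<\infty$. Such bounds at two exponents imply strong bounds between them \cite{SW}. So $\|T'\|_{L^p\to L^p}\lesssim_p\TT_\epsilon$, uniformly in the range of scales.

Let $T_0$ be a weak operator limit in $L^2(\mu)$ of a subsequence of $\sum_{|j|\le n}K_j$. It obeys the same bounds and has kernel $K$. Two disjoint bounded Borel sets can be approximated in measure, from inside, by closed sets at a positive distance. Hence $T-T_0$ commutes with multiplication by indicators, and so equals $M_m$ for some $m\in L^\infty(\mu)$. It follows that
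\[
\NN\le\|T_0\|_{L^2\to L^2}\lesssim\TT+\epsilon\NN+C(\epsilon).
\]
Fixing $\epsilon$ small enough, we get $\TT_\epsilon\lesssim\TT+1$. This proves the estimate for $T_0$.

Finally, let $X$ be geometrically doubling. By \cite[Lemma 3.3]{Hy}, if $D$ is large in terms of the geometric doubling constant, then almost every $x$ has doubling pairs $(x,j)$ with $j$ arbitrarily large. By the weak type of $\mathcal M$, almost every such $x$ is a Lebesgue point of $m$ along the balls $B(x,C_0r_j)$. For these pairs, Lemma \ref{test} gives
\[
\Big|\int m\,b_{x,j}\,d\mu\Big|=|\langle(T-T_0)b_{x,j},1_{B(x,r_{j-1})}\rangle|\lesssim(\TT+1)\mu(B(x,r_j)).
\]
Letting $j\to\infty$, we conclude that $a|m(x)|\lesssim\TT+1$.
\end{proof}

\section{Sharpness of the hypotheses}\label{sec:sharp}

In all the examples, $X$ is the space of infinite sequences in a finite alphabet, $\mu$ is the uniform product measure, $b_1=b_2=1$ and $\kappa=2$. We let $d(x,y)=2^{-k}$, where $k$ is the length of the common prefix of $x$ and $y$. The $d$-balls are the cylinders. Conditional expectation given the first $k$ digits is denoted by $E_k$.

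\subsection{The multiplier and the size condition}
Take $q$ letters, $\rho=d$ and $\lambda=1$, and let $E$ be a cylinder of length one. Then $q\mu(B\cap E)\le\mu(2B)$ for every ball $B$. So $\TT\le3$ for any symmetric operator with $|Tf|\le q\|f\|_\infty1_E$.

One such operator is $M_{q1_E}$. It has kernel zero and norm $q$. Hence the multiplier in Theorem \ref{global} cannot be bounded independently of geometric doubling.

Another is $T=1_E\sum_{k=1}^qE_k$. For its kernel, the left side of \eqref{horm} is zero and that of \eqref{size} is at most $2$. It has norm $q$ and finite rank. As $\mu$ has no atoms, $\|T-M_m\|\ge\max(\|m\|_\infty,q-\|m\|_\infty)\ge q/2$ for every $m$. Hence the right side of \eqref{size} cannot be replaced by a constant.

\subsection{Irregular quasimetrics}
It is asked in \cite[Remark 2.11(iii)]{HM} whether the regularity of $\rho$ can be dropped. It cannot, even for standard kernels and doubling measures.

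\begin{prop}
There is a compact Ahlfors regular quasimetric space carrying bounded operators $T_q$, $q\in\N$, with uniformly standard kernels, such that $T_q1=T_q^*1=0$, $|\langle T_q1_B,1_B\rangle|\le C\mu(B)$ for all $q$ and all balls $B$, and $\|T_q\|=q$.
\end{prop}

\begin{proof}
Let the alphabet be $\Z/36\Z$, with subgroups $\Gamma$ and $\Gamma'$ of index $9$ and $4$. Let $G_k=\{x:x_1=\dots=x_k=0\}$, let $V_0=X$, and put
\[
V_k=\{x\in G_{k-1}:x_k\in\Gamma\text{ or }x_{2k}\in\Gamma'\},\qquad k\ge1.
\]
These sets are symmetric, and $G_k\subset V_k\subset G_{k-1}$. So $\rho(x,y)=\inf\{2^{-k}:x-y\in V_k\}$ is a quasimetric equivalent to $d$. Its balls are the translates of the sets $V_k$. Let
\[
T_q=\sum_{k\ge1}m_k(E_k-E_{k-1}),\qquad m_k=\min(\log_2k,q)\cos(\pi\log_2k),
\]
and put $m_0=0$. This operator is symmetric and translation invariant, $T_q1=0$, and $\|T_q\|=q$. We have $|m_{k+1}-m_k|\le C$ and $|m_k+m_{2k}|\le1$. When $d(x,y)=2^{-l}$, the kernel equals $\sum_{k=0}^l(m_k-m_{k+1})36^k=O(36^l)$. Since it depends only on the ultrametric distance, it is a standard kernel.

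The indicator of $V_k$ has martingale differences only at levels $l\le k$ and at level $2k$. Also
\[
\mu(V_k)=\tfrac13\mu(G_{k-1}),\qquad\|E_k1_{V_k}\|_2^2=\big(\tfrac19+\tfrac89\cdot\tfrac1{16}\big)\mu(G_{k-1})=\tfrac12\mu(V_k),
\]
and $\|E_l1_{V_k}\|_2^2\le C36^{l-k}\mu(V_k)$ for $l\le k$. Therefore
\[
\langle T_q1_{V_k},1_{V_k}\rangle=\big(\tfrac12(m_k+m_{2k})+O(1)\big)\mu(V_k)=O(\mu(V_k)).\qedhere
\]
\end{proof}

\subsection{H\"ormander's condition in the mean}
Suzuki \cite{Su} showed that on $\R^n$ a BMO version of H\"ormander's condition suffices for passing from $L^2$ to $L^p$. Such an averaged condition does not suffice for the $T1$ theorem.

\begin{prop}
On $\{-1,1\}^\N$, with $\rho=d$ and $\lambda(x,r)=\mu(B(x,r))$, there are symmetric bounded operators $T$ of arbitrarily large norm with $T1=0$, which satisfy \eqref{size}, weak boundedness, and
\[
\frac1{\mu(B)^2}\int_B\int_B\int_{X\setminus B}|K(x,y)-K(x',y)|\,d\mu(y)\,d\mu(x)\,d\mu(x')\le C
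\]
for all balls $B$, with absolute constants.
\end{prop}

\begin{proof}
Let $q$ be large and even, and put $n=2^{q-2}$ and $\pi_0=2^{1-q}$. A block of level $0$ consists of two consecutive positions. A block of level $i$ consists of $q$ consecutive segments, each formed by one position followed by a block of level $i-1$. The length of a block of level $i$ lies between $q^i$ and $4q^i$, and every segment has odd length at least $3$. Let the first positions form a block of level $n$, and let $I$ run over it and its subblocks of level at least $1$. The numbers $a_I$ of positions preceding $I$ are distinct.

Put $\varphi_I(x)=\pm1$ if the sums of the digits of $x$ over all $q$ segments of $I$ have the sign $\pm$, and $\varphi_I(x)=0$ otherwise. Then $\int\varphi_I\,d\mu=0$ and $\int\varphi_I^2\,d\mu=\pi_0$. For $k\ge a_I$, let $w_I(k)$ be the conditional expectation of $|\varphi_I|$ given the segments of $I$ completed by position $k$. It has mean $\pi_0$, and
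\begin{equation}\label{wI}
E_k|\varphi_I|\le2w_I(k)\le2^{1+(k-a_I)/3}\pi_0.
\end{equation}
Let $\gamma_I$ be the indicator of the event $\sum_{J\supsetneq I}w_J(a_I)\le1$. It depends on the first $a_I$ digits, and its mean is at least $1/2$ because $n\pi_0=1/2$. Define
\[
T=\sum_IP_I,\qquad P_If=\pi_0^{-1}\gamma_I\,\varphi_I\,E_{a_I}(\varphi_If).
\]
Each $P_I$ is an orthogonal projection with $P_I1=0$.

Let $B$ be a cylinder of length $k$, and let $x\in B$. If $a_I\le k$, then by \eqref{wI} the kernel $K_I$ of $P_I$ satisfies $\int_B|K_I(x,y)|\,d\mu(y)\le2^{1-2(k-a_I)/3}$. If $a_I>k$, then $P_I1_B=0$, and $K_I(x,y)=0$ for $d(x,y)\ge2^{-k}$. Summing over $I$ gives \eqref{size} and weak boundedness.

For $x,x'\in B$, the inner integral in the statement is at most $\sum_I\gamma_I|\varphi_I(x)-\varphi_I(x')|$, where $I$ runs over the chain of blocks containing both $k$ and $k+1$. Its average is at most $4\sum_I\gamma_Iw_I(k)$. Let $I$ be the smallest block of the chain with $\gamma_I=1$, if there is one. Then $w_J(k)=w_J(a_I)$ for all $J\supsetneq I$, so the average is at most $8$.

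Finally, let $f$ be the sum of the digits over the block of level $n$, so that $\|f\|_2^2\le4q^n$. The sum over a segment of a block $I$ of level $i$ has mean absolute value $\gtrsim q^{(i-1)/2}$. Hence $E_{a_I}(\varphi_If)\gtrsim\pi_0q^{(i+1)/2}$ and $\|P_If\|_2^2\gtrsim\pi_0q^{i+1}$. There are $q^{n-i}$ blocks of level $i$, and so
\[
\langle Tf,f\rangle\gtrsim n\pi_0q^{n+1}\gtrsim q\|f\|_2^2.\qedhere
\]
\end{proof}

\end{document}
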